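\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\Br}{\mathcal B}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title[Branch sets of mean curvature flows]{Unique continuation and the branch set of multivalued mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study $n$-dimensional mean curvature flows that are graphs of $q$-valued $C^{1,\alpha}$ functions, for any $q$ and in any codimension. We prove that the branch set has parabolic Hausdorff dimension at most $n$. Its time slices have dimension at most $n-1$ at every time, and at most $n-2$ at almost every time. All three bounds are sharp. They extend to moving surfaces, and to every multiplicity, the bound of Simon and Wickramasekera for two-valued minimal graphs. The proof combines a parabolic frequency function with a space-like strong unique continuation theorem at branch points, and it uses no center manifold.
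\end{abstract}
\maketitle

\section{Introduction}\label{intro}
The following question arises in the regularity theory of mean curvature flow at points of higher multiplicity:
\begin{enumerate}
\item[\textbf{(B)}]\emph{A family of $n$-dimensional surfaces in $\R^{n+k}$ moves by mean curvature. Locally it is the graph of a $q$-valued function with H\"older continuous tangent planes. How large can the set of branch points be?}
\end{enumerate}
A weak flow that is close to a plane of multiplicity one is smooth, by the theorem of Brakke \cite{B}; see also Kasai--Tonegawa \cite{KT}. This fails near a plane of higher multiplicity, even for surfaces that do not move. The complex curve $y^2=z^3$ is one example, and Simon--Wickramasekera \cite{SW1} constructed many branched minimal hypersurfaces. Multivalued $C^{1,\alpha}$ graphs are the natural local model. For instance, Minter--Wickramasekera \cite{MW} showed that they describe a large class of stable minimal hypersurfaces near their flat singular points.

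For stationary graphs with $q=2$, question (B) was answered by Simon--Wickramasekera \cite{SW2}: the branch set has Hausdorff dimension at most $n-2$. Krummel--Wickramasekera \cite{KW} proved that it is rectifiable, and Hirsch--Spolaor \cite{HS} treated two-valued Lipschitz graphs. The stationary bound for general $q$ has recently been announced by Krummel--Minter--Wickramasekera \cite{KMW}, and we claim no priority in the stationary case. For moving surfaces we know of no earlier bound on the dimension, even when $q=2$ and $k=1$.

Let us formulate the problem precisely. Write $X=(x,t)\in\R^n\times\R$, $|X|=\max(|x|,|t|^{1/2})$ and $Q_r(X)=B_r(x)\times(t-r^2,t)$. Let $\Omega\subset\R^n\times\R$ be open and let $0<\alpha<1$. A $q$-valued function $u$ assigns to each $X\in\Omega$ an unordered $q$-tuple of values $u_i(X)\in\R^k$. We say that $u$ is of class $C^{1,\alpha}$ if each value comes with a $k\times n$ matrix $Du_i(X)$, and if for any $X,X'$ in a compact set the sheets can be paired so that
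\begin{equation}\label{eq:holder}
\begin{aligned}
|Du_i(X')-Du_i(X)|&\le L|X'-X|^\alpha,\\
|u_i(X')-u_i(X)-Du_i(X)(x'-x)|&\le L|X'-X|^{1+\alpha}.
\end{aligned}
\end{equation}
The pairs $(u_i,Du_i)$ are the \emph{jets} of $u$. Put
\[F(p)=\sqrt{\det(I+p^Tp)},\qquad B(p)=F(p)(I+pp^T)^{-1},\qquad a(p)=(I+p^Tp)^{-1}.\]
We call such a function a \emph{solution} if $u\in W^{1,2}_{\rm loc}(\Omega)$ and
\begin{equation}\label{eq:weak}
\int_\Omega\sum_{i=1}^q\Big(F'(Du_i):D[\phi(X,u_i)]+B(Du_i)\partial_tu_i\cdot\phi(X,u_i)\Big)\,dX=0
\end{equation}
for all $\phi\in C_c^\infty(\Omega\times\R^k,\R^k)$. Here $D$ is the total derivative in $x$. Equation \eqref{eq:weak} is the first variation formula for vertical vector fields. It holds whenever the generalized mean curvature of the graph equals its normal velocity at almost every time. No second derivatives, stability or minimizing property are assumed.

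A point $(x_0,t_0)$ is \emph{unbranched} if, near $x_0$, the slice $u(\cdot,t_0)$ consists of $q$ single-valued $C^1$ functions, any two of which are either identical or nowhere tangent. The remaining points form the \emph{branch set} $\Br$, with slices $\Br_t$. Thus, as in \cite{SW2}, we also count the points where distinct sheets merely touch.

This article has two aims. The first is to show that if $q$ sheets have contact of infinite order at a point, then they coincide nearby on the time slice through that point. The second is to answer (B). We prove that, for every solution,
\begin{equation}\label{eq:main}
\dim_P\Br\le n,\qquad \dim\Br_t\le n-1\ \text{ for all }t,\qquad \dim\Br_t\le n-2\ \text{ for a.e. }t,
\end{equation}
where $\dim_P$ is Hausdorff dimension for the distance $|X-X'|$. The static surface $\{y^2=z^3\}\times\R^{n-2}$ gives equality in the first and third bounds. The two sheets $0$ and $t-\log\cos x_1$ give equality in the second at $t=0$. We stress that \eqref{eq:holder} is a hypothesis, as it is in \cite{SW2}. We make no claim about arbitrary Brakke flows.

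Following Almgren \cite{A} and \cite{SW2}, we split $u$ into its average $w$ and the deviation $v=u-w$. The deviation solves a parabolic system whose coefficients depend on $Dw$. For linear equations with coefficients that are Lipschitz in the parabolic distance, unique continuation along time slices is known from the work of Escauriaza--Fern\'andez \cite{EF}, Fern\'andez \cite{F} and Alessandrini--Vessella \cite{AV}. For H\"older coefficients it is false, by the example of Pli\'s \cite{Pl}. In the stationary two-valued case $Dw$ is Lipschitz \cite{SW2}, but for general $q$ we only know that it is H\"older continuous. Almgren met the same obstacle for area minimizers and overcame it by constructing a center manifold.

We proceed differently. The average is regular wherever $v$ is very small, and a Carleman inequality makes $v$ much smaller still in almost all of such a region. We alternate between these two facts on shorter and shorter time intervals, and the total loss of radius is summable. The Carleman weight is of the type used by Escauriaza--Vega \cite{EV} and in \cite{EF}. At points of finite order, H\"older coefficients are enough. There we use the parabolic frequency of Poon \cite{P}, followed by a dimension reduction in the spirit of Han--Lin \cite{HL} and White \cite{W}.

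In Sect.~\ref{sec:curv} we prove that solutions have square integrable second derivatives across the branch set (Theorem~\ref{thm:strong}), and we derive local estimates for $v$. Sect.~\ref{sec:UC} contains the unique continuation result, Theorem~\ref{thm:UC}. In Sect.~\ref{sec:dim} we establish the monotonicity of the frequency and prove \eqref{eq:main} as Theorem~\ref{thm:dim}.

\section{Square integrability of the curvature}\label{sec:curv}
We use the calculus of multivalued Sobolev functions from \cite{DS1}: approximate differentials, the chain rule, and the vanishing of derivatives almost everywhere on level sets. Norms and scalar products include a sum over the sheets. We write $\|g\|_{X,r}$ for the root mean square of $g$ over $Q_r(X)$, and omit $X$ when it is clear. Set
\[w=\frac1q\sum_iu_i,\qquad v_i=u_i-w,\qquad K=\{X:\ v=0\text{ and }Dv=0\text{ at }X\}.\]
So $K$ is the closed set on which all $q$ jets agree.

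For a smooth single-valued $g$, the formula for the mean curvature of a graph reads
\begin{equation}\label{eq:alg}
\dv F'(Dg)=B(Dg)\big(a(Dg):D^2g\big).
\end{equation}
In particular $F''$ satisfies the strict Legendre--Hadamard condition. Subtracting an affine function of $x$ and changing $x$ linearly modifies $F$, $B$ and $a$. It preserves \eqref{eq:weak}, \eqref{eq:alg} and the positivity of $B$ and $a$, and we use nothing else about these functions. Hence at a given point of $K$ we may arrange that $Du=0$ and $a(0)=I$. We call this \emph{normalizing}.

Near any point $X_0$ the function $u$ splits into $C^{1,\alpha}$ \emph{clusters} $u^\beta$, one for each distinct jet at $X_0$.

\begin{lemma}\label{lem:cluster}
Each cluster is a solution in a neighborhood of $X_0$.
\end{lemma}
\begin{proof}
On almost every line parallel to a coordinate axis, a continuous selection of $u^\beta$ is a continuous selection from finitely many $W^{1,2}$ functions. Therefore $u^\beta\in W^{1,2}$.

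Two clusters with different values at $X_0$ have disjoint graphs nearby. Suppose $u^\beta$ and $u^\gamma$ have the same value at $X_0$. Then their gradients differ, so some component of all the differences $u^\beta_i-u^\gamma_j$ increases in some spatial direction at a rate at least $c>0$. Arrange these scalar differences in increasing order, and let $f_m$ run over the resulting functions for all such pairs of clusters. Each $f_m$ is continuous and Lipschitz in $x$, and $|\{|f_m|\le2\delta\}|\le C\delta$.

Let $\eta_\delta=\prod_m\chi(f_m/\delta)$, where $\chi=0$ on $[-1,1]$ and $\chi=1$ outside $[-2,2]$. Over the support of $\eta_\delta$ the graphs of the clusters are disjoint. So \eqref{eq:weak} holds for $u^\beta$ with the test function $\eta_\delta\phi$. Now $\eta_\delta\to1$ in $L^1$ and $\int|D\eta_\delta|\le C$, which gives $\int V\cdot D\eta_\delta\to0$ for every continuous compactly supported $V$. We apply this to $V=\sum_iF'(Du_i^\beta)^T\phi(X,u^\beta_i)$ and let $\delta\to0$.
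\end{proof}

Multivalued functions cannot be mollified, so we must keep track of which integrations by parts are allowed. Let $\W$ be the class of multivalued $z\in C^{1,\alpha}\cap W^{1,2}_{\rm loc}$ with the following three properties. The jets of $z$ lie locally in $L^2_tW^{1,2}_x$. The Hessians $D^2z_i$ are symmetric. Finally,
\begin{equation}\label{eq:E}
\int\sum_i\Big(\Phi_t+\Phi_y\cdot\partial_tz_i-D_j(\Phi_{p_j})\cdot\partial_tz_i\Big)\,dX=0
\end{equation}
for every smooth $\Phi(X,y,p)$ with compact support in $X$, evaluated at $(X,z_i,Dz_i)$. This identity is a substitute for the chain rule in time.

Membership in $\W$ is a local property. A single-valued $g\in C^{1,\alpha}$ with $D^2g,\partial_tg\in L^2_{\rm loc}$ belongs to $\W$, by mollification. If also $z\in\W$ and $m$ is smooth, then $mz+g\in\W$. For smooth $g$ this follows by applying \eqref{eq:E} to $\Phi(X,my+g,mp+y\otimes Dm+Dg)$ and integrating by parts in $x$. The general case follows by approximation.

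The graph of a Lipschitz multivalued map has no interior boundary \cite[Theorem 2.1]{DS2}. By Lipschitz truncation, it follows that $\int\sum_i(D_j\Phi\,D_l\Psi-D_l\Phi\,D_j\Psi)=0$ whenever $\Phi,\Psi$ are smooth functions of $x$ and of the values of a bounded multivalued Sobolev map, and $\Phi$ has compact support in $x$. Applying this to the jets of $z\in\W$, we get
\begin{equation}\label{eq:N}
\int\zeta\big(|D^2z|^2-|\Delta z|^2\big)=\int\sum_i(Dz_i\,D\zeta)\cdot\Delta z_i-\frac12\int D\zeta\cdot D|Dz|^2
\end{equation}
for all bounded, compactly supported $\zeta$ with $D\zeta\in L^2$. In particular,
\begin{equation}\label{eq:N2}
\int\xi^2|D^2z|^2\le2\int\xi^2|\Delta z|^2+C\int|D\xi|^2|Dz|^2.
\end{equation}

\begin{theorem}\label{thm:strong}
Every solution belongs to $\W$ and satisfies $\partial_tu_i=a(Du_i):D^2u_i$ almost everywhere. Consequently $v,w\in\W$, and
\begin{equation}\label{eq:vw}
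|\partial_tv-a(Dw):D^2v|+|\partial_tw-a(Dw):D^2w|\le C|Dv||D^2u|.
\end{equation}
\end{theorem}
\begin{proof}
Inequality \eqref{eq:vw} follows from the equation by averaging over the sheets and subtracting. For the rest we use induction on $q$. By Lemma~\ref{lem:cluster}, the theorem holds on $\Omega\setminus K$, which is empty if $q=1$. Normalize at a point of $K$, and choose a neighborhood $U$ in which $|Du|\le\eps$. Put $\psi=|Dv|$. On $U\setminus K$ we have
\begin{equation}\label{eq:lap}
\begin{aligned}
|\Delta v|&\le C|\partial_tu|+C\eps|D^2v|+C\psi|D^2w|,\\
|\Delta w|&\le C|\partial_tu|+C\eps|D^2v|+C\eps|D^2w|.
\end{aligned}
\end{equation}

Fix $\eta\in C_c^\infty(U)$ and define
\[A(\delta)=\int_{\{\psi>\delta\}}\eta^2|D^2v|^2,\qquad A^*(\delta)=\int_{\{\psi>\delta\}}\eta^2\psi^2|D^2w|^2.\]
Below, $C_1$ may depend on $u$ and $\eta$, while $C$ is independent of $\eps$. Neither depends on $\delta$. The set $\{\psi>\delta\}$ has distance at least $c\delta^{1/\alpha}$ from $K$. So \eqref{eq:N2} for $u$, with a cutoff supported in $U\setminus K$, gives $A(\delta)\le C_1\delta^{-2/\alpha}$.

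Next apply \eqref{eq:N2} to $w$ with $\xi=\eta(\psi-\delta)_+$. Since $|D\psi|\le|D^2v|$ and $|Dw|\le\eps$, we obtain from \eqref{eq:lap} that
\[A^*(2\delta)\le C_1+C\eps^2A(\delta).\]
Now apply \eqref{eq:N} to $v$ with $\zeta=\eta^2\theta(\psi)$. Here $\theta=0$ on $[0,\delta]$, $\theta=1$ on $[2\delta,\infty)$ and $0\le\theta'\le2/\delta$. The terms containing $\theta'$ are at most
\[\eta^2\theta'\psi\big(|D\psi||\Delta v|-|D\psi|^2\big)\le\eta^2|\Delta v|^2\,\mathbf 1_{\{\psi>\delta\}}.\]
Hence
\[A(2\delta)\le C_1+C\int_{\{\psi>\delta\}}\eta^2|\Delta v|^2\le C_1+C\eps^2A(\delta)+CA^*(\delta).\]
Together these give $A(4\delta)\le C_1+C\eps^2A(\delta)$. Choose $\eps$ so that $C\eps^2<\frac12\,4^{-2/\alpha}$. Iterating and using the polynomial bound, we see that $A$ and $A^*$ stay bounded as $\delta\to0$. Also $D^2v=0$ almost everywhere on $\{\psi=0\}\setminus K$. So $D^2v$ and $\psi D^2w$ are square integrable on $U\setminus K$, up to $K$.

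A continuous function that vanishes on $K$, and has a square integrable spatial gradient off $K$, has a square integrable spatial gradient across $K$. This applies to the jets of $v$. It also applies to
\[E=\sum_i\big(F'(Du_i)-F'(Dw)\big),\]
because $|DE|\le C|D^2v|+C\psi|D^2w|$ off $K$. Testing \eqref{eq:weak} with functions of $X$ alone gives
\[q\dv F'(Dw)=\sum_iB(Du_i)\partial_tu_i-\dv E\in L^2_{\rm loc}(U).\]
Since $|Dw|\le\eps$, difference quotients in $x$ and G\aa rding's inequality yield $D^2w\in L^2_{\rm loc}(U)$. Almost everywhere on $K$ the quantities $DE$, $D^2v$ and $\partial_tv$ vanish. So the Hessians are symmetric there, and \eqref{eq:alg} gives the equation on $K$.

It remains to prove \eqref{eq:E} for $v$ in $U$. We know it in $U\setminus K$. Write $\Phi=\Phi^0+\Phi^1$, where $\Phi^0$ is the first order Taylor polynomial in $(y,p)$ at $(0,0)$. The identity holds for $\Phi^0$ because $\sum_iv_i=0$. It holds for $\chi(|(y,p)|/\delta)\Phi^1$, with $\chi$ as in Lemma~\ref{lem:cluster}, because the integrand is then supported away from $K$. The derivatives of this function that occur in \eqref{eq:E} are bounded uniformly in $\delta$, and $\partial_tv_i=0$ almost everywhere on $\{v_i=0\}$. Dominated convergence gives the identity for $\Phi^1$. Thus $v\in\W$, and $u=v+w\in\W$.
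\end{proof}

We can now estimate $v$ in terms of itself, however small it is compared with $w$.

\begin{lemma}\label{lem:local}
Let $P$ be a matrix in a fixed bounded set. There is $\omega_0>0$ such that, if $|Du_i-P|\le\omega\le\omega_0$ on $Q_{2\ell}(X)\Subset\Omega$ for all $i$, then
\begin{equation}\label{eq:local}
\|D^2v\|_\ell+\|\partial_tv\|_\ell+\frac1\omega\big\||Dv||D^2u|\big\|_\ell\le\frac C\ell\|Dv\|_{2\ell},\qquad\|Dv\|_\ell\le\frac C\ell\|v\|_{2\ell}.
\end{equation}
Consequently, for any matrix field $A$ with $|A-a(P)|\le C\omega$,
\begin{equation}\label{eq:error}
\|\partial_tv-A:D^2v\|_\ell\le C\omega\ell^{-1}\|Dv\|_{2\ell}.
\end{equation}
\end{lemma}
\begin{proof}
We may assume $\ell=1$, $P=0$ and $a(0)=I$. With $\psi=|Dv|\le C\omega$, \eqref{eq:vw} gives
\[|\partial_tv-\Delta v|\le C\omega|D^2v|+C\psi|D^2w|,\qquad|\partial_tw-\Delta w|\le C\omega\big(|D^2v|+|D^2w|\big).\]
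For a cutoff $\zeta\ge0$ put
\[E_v=\int\zeta^2|D^2v|^2,\quad E_w=\int\zeta^2\psi^2|D^2w|^2,\quad E_0=\int\big(|D\zeta|^2+\zeta(\zeta_t)_+\big)\psi^2,\]
and $T^2=E_v+E_w+E_0$. Identity \eqref{eq:E} with $\Phi=\zeta^2|p|^2/2$ gives $\int\zeta^2\Delta v\cdot\partial_tv\le E_0+CE_0^{1/2}T$. Combining this with \eqref{eq:N2}, we find for small $\omega$ that
\begin{equation}\label{eq:Ev}
E_v\le C(E_w+E_0).
\end{equation}
Next take $\Phi=\zeta^2|Dw|^2|p|^2/2$. We first replace $w$ by a mollification, integrate the term containing $D\partial_tw$ by parts, and pass to the limit. The result is
\[\int\dv(\zeta^2\psi^2Dw)\cdot\partial_tw+\int\sum_i\dv(\zeta^2|Dw|^2Dv_i)\cdot\partial_tv_i=\int\zeta\zeta_t|Dw|^2\psi^2.\]
Every term other than $\zeta^2\psi^2\Delta w\cdot\partial_tw$ contains a factor $|Dw|\le\omega$. Using the bounds
\[\psi|\partial_tw|\le C\psi|D^2w|+C\omega^2|D^2v|,\qquad|\partial_tv|\le C|D^2v|+C\psi|D^2w|,\]
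we obtain
\[\int\zeta^2\psi^2|\Delta w|^2\le C\omega E_w^{1/2}T+C\omega^2T^2.\]
Now \eqref{eq:N2} for $w$, with $\xi=\zeta\psi$, gives $E_w\le C\omega^2T^2$. Together with \eqref{eq:Ev}, this shows that $E_v+\omega^{-2}E_w\le CE_0$.

Only an upper bound on $\zeta_t$ was used, so the cutoff may drop to zero as steeply as we wish at the top of the cylinder. Taking $\zeta=\eta^2$ gives $E_0\le C\int\eta^2\psi^2$, and the first estimate follows. For the second, integrate by parts in $x$:
\[\int\eta^2\psi^2\le C\|v\|_2\Big(E_v+\int\eta^2\psi^2\Big)^{1/2}\le C\|v\|_2\Big(\int\eta^2\psi^2\Big)^{1/2}.\]
Finally, \eqref{eq:error} follows from \eqref{eq:vw} and \eqref{eq:local}.
\end{proof}

\section{Unique continuation}\label{sec:UC}
We say that $X_0\in K$ has \emph{infinite order} if $\|v\|_{X_0,r}=O(r^m)$ for every $m$. Throughout this section the origin is such a point, $u$ is normalized there, and $s=-t$. By \eqref{eq:local} and the H\"older continuity of the jets,
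\begin{equation}\label{eq:inf}
|v(X)|+|Dv(X)|\le C_m|X|^m\qquad(t\le0,\ m=1,2,\dots).
\end{equation}
Fix a small $r_0$ such that
\begin{equation}\label{eq:r0}
|Dv(X)|\le r\quad\text{whenever }t\le0,\ |X|\le2r^{\alpha/10}\text{ and }r\le r_0.
\end{equation}
Call a point $X=(x,-s)\in Q_{r_0/16}(0)$ \emph{flat} if
\[\sup_{Q_r(X)}|Dv|\le r\qquad\text{for all }r\in[s^{1/(2\alpha)},r_0].\]
By \eqref{eq:r0}, the points $(0,-s)$ are flat. Our first lemma says that, on the flat points, the coefficients in \eqref{eq:vw} are close to Lipschitz ones.

\begin{lemma}\label{lem:flat}
There is a Lipschitz matrix field $\mathcal P(x)$ with $\mathcal P(0)=0$ such that $|Du_i(X)-\mathcal P(x)|\le Cs^{1/2}$ for every $i$ and every flat point $X$.
\end{lemma}
\begin{proof}
Let $X$ be flat, put $\mu=s^{1/(2\alpha)}$, and let $\mu\le r\le r_0/2$. By \eqref{eq:vw} and Lemma~\ref{lem:local} with $\omega=Cr^\alpha$,
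\[\|\partial_tw-a(Dw(X)):D^2w\|_{X,r}\le Cr^\alpha\big(1+\|D^2w\|_{X,r}\big).\]
Let $e(r)$ be the root mean square oscillation of $D^2w$ on $Q_r(X)$, and let $b(r)$ be one plus the norm of its mean. Compare $w$ with the solution of the constant coefficient equation that has the same parabolic boundary values on $Q_r(X)$. The $L^2$ estimate and the interior estimates for that equation \cite{L} give, for a small fixed $\theta$,
\[e(\theta r)\le\tfrac12e(r)+Cr^\alpha\big(b(r)+e(r)\big),\qquad b(\theta r)\le b(r)+C_2e(r).\]
So $b+2C_2e$ grows by a factor of at most $1+Cr^\alpha$ when $r$ is replaced by $\theta r$. It follows that $\|D^2w\|_{X,r}+\|\partial_tw\|_{X,r}\le C$ for $\mu\le r\le r_0/2$.

By the parabolic Poincar\'e inequality, the root mean square oscillation of $Dw$ on $Q_r(X)$ is at most $Cr$. Sum this over dyadic scales down to $\mu$, and use \eqref{eq:holder} below that scale. This gives $\|Dw-Dw(X)\|_{X,r}\le C(r+s^{1/2})$.

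For two flat points, take $r=2(|x-x'|+s^{1/2}+s'^{1/2})$. The two cylinders of radius $r$ overlap in a fixed fraction of their volume, so
\[|Dw(X)-Dw(X')|\le C_3\big(|x-x'|+s^{1/2}+s'^{1/2}\big).\]
Define $\mathcal P(x)$, entry by entry, as the infimum of $Dw(X')+C_3(|x-x'|+s'^{1/2})$ over all flat $X'$. Then $\mathcal P$ is Lipschitz, and $|\mathcal P(x)-Dw(X)|\le Cs^{1/2}$ at flat points. Flatness also gives $|Dv(X)|\le s^{1/2}$. Letting $X=(0,-s)\to0$ shows that $\mathcal P(0)=0$.
\end{proof}

For parameters $s_0,\tau>0$ and $0<s\le s_0$, set
\[\sigma=\frac s{s_0},\qquad h(\sigma)=\sigma^{1/4}-1-\log\sigma,\qquad\varphi=\tau h(\sigma)-\frac{|x|^2}{8s}.\]
Note that $0\le h(\sigma)\le\log(1/\sigma)$.

\begin{lemma}\label{lem:carl}
Let $A(x)$ be a Lipschitz symmetric matrix field with $A(0)=I$. There is $\eps_1>0$ with the following property. If $s_0\le\eps_1$, $\tau\ge1/\eps_1$, and $z\in\W$ has compact support in $\{0<\sigma<1,\ |x|\le\eps_1\sigma^{1/4}\}$, then
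\[\int\sigma^{1/4}\Big(|Dz|^2+\frac\tau s|z|^2\Big)e^{2\varphi}\le C\int s\,|\partial_tz-A:D^2z|^2e^{2\varphi}.\]
\end{lemma}
\begin{proof}
By approximation we may take $A$ smooth. We may also replace $A:D^2z$ by $\dv(ADz)$, since the difference is $O(|Dz|)$ and $s\le\eps_1\sigma^{1/4}$. Put $y=e^\varphi z\in\W$ and $\gamma=\sigma^{1/4}/64$, and define
\[Sy=\dv(ADy)+Vy,\qquad Ty=s\partial_sy+\tfrac12Ax\cdot Dy+\big(\tfrac n4-\gamma\big)y,\]
where
\[V=AD\varphi\cdot D\varphi-\varphi_s=-\frac{|x|^2}{16s^2}+\frac{(A-I)x\cdot x}{16s^2}+\frac\tau s\Big(1-\frac{\sigma^{1/4}}4\Big).\]
Then
\begin{equation}\label{eq:conj}
e^\varphi\big(\partial_sz+\dv(ADz)\big)=Sy+s^{-1}Ty+O\big(\sigma^{1/4}|y|/s\big).
\end{equation}

We compute $\int Sy\cdot Ty$. Identity \eqref{eq:E} with $\Phi=\frac s2Ap\cdot p$ gives
\[\int\dv(ADy)\cdot s\partial_sy=\frac12\int ADy\cdot Dy.\]
The spatial chain rule and the symmetry of $D^2y_i$ give
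\[\int\dv(ADy)\cdot\big(\tfrac12Ax\cdot Dy\big)=\Big(\frac n4-\frac12\Big)\int ADy\cdot Dy+O\Big(\int|x||Dy|^2\Big).\]
Therefore
\[\int\dv(ADy)\cdot Ty=\int\gamma\,ADy\cdot Dy+O\Big(\int|x||Dy|^2\Big).\]
For the potential term we have
\[\int Vy\cdot Ty=\int\Big(-\frac12\big[\partial_s(sV)+\tfrac12Ax\cdot DV\big]-\gamma V+O(|x||V|)\Big)|y|^2.\]
The terms quadratic in $x$ cancel inside the square bracket, which equals $-4\gamma\tau/s+O(|x|^3/s^2)$. Since $|x|\le64\eps_1\gamma$ on the support of $y$, we conclude for small $\eps_1$ that
\[\int Sy\cdot Ty\ge c\int\sigma^{1/4}\Big(|Dy|^2+\Big(\frac\tau s+\frac{|x|^2}{s^2}\Big)|y|^2\Big).\]
Now $\int s|Sy+s^{-1}Ty|^2\ge4\int Sy\cdot Ty$, and the remainder in \eqref{eq:conj} is absorbed when $\tau$ is large. The lemma follows because $e^\varphi|Dz|\le|Dy|+|x||y|/(4s)$.
\end{proof}

\begin{theorem}\label{thm:UC}
Let $u$ be a solution, and let $(x_0,t_0)\in K$ have infinite order. Then $v(\cdot,t_0)=0$ in a neighborhood of $x_0$.
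\end{theorem}
\begin{proof}
We keep the normalization above. For a small $s_1>0$ define
\[s_{j+1}=s_j^2,\qquad\kappa_j=s_j^{1/8},\qquad R_1=s_1^{1/16},\qquad R_{j+1}=R_j-5\kappa_j,\]
so that $R_j\ge R_1/2$ for all $j$. We claim that
\begin{equation}\tag{$H_j$}
|Dv|\le s_j^{2/\alpha}\quad\text{on }B_{R_j}\times[-s_j,0]
\end{equation}
for every $j$. This gives $Dv(\cdot,0)=0$ on $B_{R_1/2}$. Since $v(0)=0$, the theorem follows.

Statement $(H_1)$ follows from \eqref{eq:inf}. Assume $(H_1),\dots,(H_j)$ and write $\kappa=\kappa_j$. The constants below may depend on $u$, but not on $s_1$ or $j$.

\smallskip
\emph{Step 1: choice of the weight.} The function $\rho(\sigma)=(8\sigma h(\sigma))^{1/2}$ satisfies $\rho(\sigma)\le C\sigma^{1/4}$ and attains its maximum $\rho_*$ at some $\sigma_*\in(0,1)$. Put
\[s_0=s_j/2,\qquad b=(R_j-2\kappa)/\rho_*,\qquad\tau=b^2/s_0.\]
Then $cs_j^{-7/8}\le\tau\le1/s_0$, and
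\begin{equation}\label{eq:phi}
\varphi=\frac\tau{8\sigma}\Big(\rho(\sigma)^2-\frac{|x|^2}{b^2}\Big).
\end{equation}
On $\mathcal E=\{0<\sigma\le1,\ \varphi\ge0\}$ we have $|x|\le R_j-2\kappa$ and $|x|\le Cb\sigma^{1/4}$.

\smallskip
\emph{Step 2: every $X\in\mathcal E$ is flat.} Let $s^{1/(2\alpha)}\le r\le r_0$. There are three cases.

If $s\le s_j^2$, then $\sigma\le2s^{1/2}$, so $|X|\le s^{1/8}\le r^{\alpha/4}$ and \eqref{eq:r0} applies.

If $r^2+s>s_1$, then $r^2\ge s_1/2$, so $|X|\le s_1^{1/16}\le r^{\alpha/10}$ and \eqref{eq:r0} applies again.

In the remaining case, let $i\le j$ be the largest index with $r^2+s\le s_i$. Since $r\le\kappa_i$, the cylinder $Q_r(X)$ lies in $B_{R_i}\times[-s_i,0]$. Moreover $s_i^2<r^2+s\le2r^{2\alpha}$. So $(H_i)$ gives $|Dv|\le Cr^2\le r$ on $Q_r(X)$.

\smallskip
\emph{Step 3: smallness on a thin slab.} Let $A=a(\mathcal P)$. To each $X$ with $\varphi(X)\ge1$ attach the radius
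\[\ell(X)=c\Big(\frac s{\tau(1+\log(1/\sigma))}\Big)^{1/2}.\]
If $c$ is small, then on $Q_{2\ell}(X)$ the function $\varphi$ varies by at most $1/2$, and $s$ varies by at most a factor $2$. In particular $Q_{2\ell}(X)\subset\mathcal E$. By Step 2 and Lemma~\ref{lem:flat}, estimate \eqref{eq:error} holds on this cylinder with $\omega=Cs^{1/2}$. Summing over a covering with bounded overlap, we get
\begin{equation}\label{eq:absorb}
\begin{aligned}
\int_{\{\varphi\ge1\}}s|\partial_tv-A:D^2v|^2e^{2\varphi}&\le C\int_{\mathcal E}s\tau\big(1+\log\tfrac1\sigma\big)|Dv|^2e^{2\varphi}\\
&\le Cb^2\int_{\mathcal E}\sigma^{1/4}|Dv|^2e^{2\varphi}.
\end{aligned}
\end{equation}
The last integral is finite by \eqref{eq:inf}, since $e^\varphi\le\sigma^{-\tau}$ and $|x|\le C\sigma^{1/4}$ on $\mathcal E$.

Apply Lemma~\ref{lem:carl} to $z=\chi(\varphi)\chi(s/\delta)v$, where $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The terms produced by the second cutoff tend to zero with $\delta$, again by \eqref{eq:inf}. Those produced by the first cutoff are supported in $\{1\le\varphi\le2\}$ and are bounded pointwise by $Cs^{-5}(|v|^2+|Dv|^2)$. Their integral is at most $Cs_j^{-10}$, because $|v|+|Dv|\le Cs^3$ on $\mathcal E\cap\{s\le s_j^2\}$. As $b\le CR_1$ is small, the part of \eqref{eq:absorb} over $\{\varphi\ge2\}$ can be absorbed, and the rest is bounded. Thus
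\[\int_{\{\varphi\ge2\}}\sigma^{1/4}\big(|Dv|^2+|v|^2\big)e^{2\varphi}\le Cs_j^{-10}.\]
By \eqref{eq:phi}, on the slab
\[\mathcal S=\{|x|\le R_j-3\kappa,\ |\sigma-\sigma_*|\le c\kappa\}\]
we have $\varphi\ge c\tau\kappa\ge cs_j^{-3/4}$. Therefore
\begin{equation}\label{eq:slab}
\int_{\mathcal S}\big(|v|^2+|Dv|^2\big)\le\exp(-s_j^{-1/2}).
\end{equation}

\smallskip
\emph{Step 4: smallness up to time zero.} Put $\ell=s_j^{5/8}$ and $t_1=-\sigma_*s_0$. The duration of $\mathcal S$ is much larger than $\ell^2$. Fix $x_1\in B_{R_{j+1}}$ and let
\[m=\exp\Big(-\frac{(\ell^2+|x-x_1|^2)^{1/2}}\ell-\frac{M(t-t_1)}{\ell^2}\Big).\]
Let $\eta$ be a cutoff on $\{t\le0\}$ that equals $1$ on $\mathcal C=B_\kappa(x_1)\times[t_1,0]$ and is supported in $B_{3\kappa/2}(x_1)\times[t_1-\ell^2,0]$. Put $\mathcal C'=B_{2\kappa}(x_1)\times[t_1-10\ell^2,0]$. By \eqref{eq:vw},
\[\tfrac12\partial_t|v|^2-\tfrac12\dv\big(a(Dw)D|v|^2\big)+a(Dw)Dv\cdot Dv\le C|v||Dv||D^2u|.\]
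Multiply by $\eta^2m$ and integrate over $\{t\le0\}$. For a sufficiently large fixed $M$, the term arising from $m_t$ absorbs those arising from $Dm$ and from Young's inequality. We are left with
\[\int_{\mathcal C}m|Dv|^2\le C\ell^2\int\eta^2m|Dv|^2|D^2u|^2+\frac C{\ell^2}\int_{\mathcal C'\setminus\mathcal C}m\big(|v|^2+|Dv|^2\big).\]

By $(H_j)$, Lemma~\ref{lem:local} applies on cylinders of radius $2\ell$ in $\mathcal C'$, with $\omega=C\ell^\alpha$. The weight $m$ is comparable to a constant on each of them. So the first term on the right is at most $C\ell^{2\alpha}\int_{\mathcal C'}m|Dv|^2$, and its part over $\mathcal C$ is absorbed.

A point of $\mathcal C'\setminus\mathcal C$ either lies in $\mathcal S$, or satisfies $|x-x_1|\ge\kappa$, in which case $m\le C\exp(-s_j^{-1/2})$. On the other hand, $m\ge c\exp(-Ms_j^{-1/4})$ on $B_\ell(x_1)\times[t_1,0]$. With \eqref{eq:slab} we conclude that
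\[\int_{B_\ell(x_1)\times[t_1,0]}|Dv|^2\le\exp\big(-\tfrac12s_j^{-1/2}\big).\]
Suppose that $|Dv(x_1,t)|>s_j^{4/\alpha}$ for some $t\in[-s_j^2,0]$. Then \eqref{eq:holder} would bound this integral from below by a constant times a fixed power of $s_j$. That is impossible when $s_1$ is small, and so $(H_{j+1})$ holds.
\end{proof}

\section{Size of the branch set}\label{sec:dim}
Let $\K$ be the set of points of $K$ that do not have infinite order. For $X_0=(x_0,t_0)$ write
\[Z_{X_0}=(x-x_0)\cdot D+2(t-t_0)\partial_t.\]
We first show that $v$ is asymptotically homogeneous at each point of $\K$. The frequency function below is that of Poon \cite{P}.

\begin{lemma}\label{lem:mono}
For each $X_0\in\K$ we have $\limsup_{r\to0}\|v\|_{X_0,2r}/\|v\|_{X_0,r}<\infty$. Moreover, there is a number $\nu(X_0)\ge1+\alpha$ such that, for every $R>1$,
\begin{equation}\label{eq:homog}
r^{-n-2}\int_{Q_{Rr}(X_0)\cap\{t<t_0-r^2/R\}}|Z_{X_0}v-\nu(X_0)v|^2=o\big(\|v\|_{X_0,r}^2\big)\quad\text{as }r\to0.
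\end{equation}
\end{lemma}
\begin{proof}
Take $X_0=0$, normalize, and put $s=-t$ and $Z=Z_0$. Let
\[d=\liminf_{r\to0}\frac{\log\|v\|_r}{\log r}<\infty.\]
Let $V=\eta(x)v$ for a fixed cutoff $\eta$ equal to $1$ near $0$, and let $f=\partial_tV-\Delta V$. Since $\|v\|_r\le Cr^{d-\alpha/4}$, Lemma~\ref{lem:local} with $\omega=Cr^\alpha$ gives
\begin{equation}\label{eq:f}
\|f\|_r\le Cr^{d-2+3\alpha/4}.
\end{equation}
Let $\langle\cdot,\cdot\rangle$ and $|\cdot|_G$ denote the scalar product and norm on the slice $t=-s$, with respect to the weight $G=(4\pi s)^{-n/2}e^{-|x|^2/4s}$. Define
\[H(s)=|V|_G^2,\qquad I(s)=2s|DV|_G^2,\qquad N=\frac IH,\qquad e^2=\frac{s^2|f|_G^2}H.\]
Decomposing space into dyadic annuli and using \eqref{eq:f}, we find
\begin{equation}\label{eq:fG}
\int_s^{2s}s'|f|_G^2\,ds'\le Cs^{d+3\alpha/4}.
\end{equation}

The scalar function $|V|$ satisfies $(\partial_t-\Delta)|V|\le|f|$. Apply Duhamel's formula starting at time $-4r^2$, and estimate the initial term by the Cauchy--Schwarz inequality with weight $G$. This yields
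\begin{equation}\label{eq:forward}
\|v\|_r^2\le CH(4r^2)+Cr^{2d+3\alpha/2}.
\end{equation}
By the definition of $d$, it follows that $H(s)\ge s^{d+\alpha/4}$ for a sequence $s\to0$.

Put $Y=ZV+sf$. The chain rule, together with \eqref{eq:E} for the derivative of $I$, gives for almost every $s$
\[sH'=\langle V,Y-sf\rangle,\qquad I=\langle V,Y+sf\rangle,\qquad sI'=|Y|_G^2-s^2|f|_G^2.\]
Hence, with $\lambda=\langle V,Y\rangle/H$, wherever $H>0$ we have
\begin{equation}\label{eq:mono}
sN'\ge\frac{|Y-\lambda V|_G^2}H-e^2,\qquad\Big|\frac{sH'}H-N\Big|\le2e,\qquad|\lambda-N|\le e.
\end{equation}
Let $d_1=d+\alpha/2$. On any interval $[s_-,s_+]$ on which $H\ge s^{d_1}$, estimate \eqref{eq:fG} gives
\begin{equation}\label{eq:esum}
\int_{s_-}^{s_+}(e+e^2)\frac{ds}s\le Cs_+^{\alpha/8}.
\end{equation}

We claim that $H\ge s^{d_1}$ for all small $s$. Otherwise there are arbitrarily small $s_-<s_*<s_+$ such that $\mathcal L=\log(H/s^{d_1})$ is nonnegative on $[s_-,s_+]$, vanishes at $s_\pm$, and satisfies $\mathcal L(s_*)\ge\frac\alpha4|\log s_*|$. By \eqref{eq:mono} and \eqref{eq:esum}, $N\ge d_1$ at some point of $[s_-,s_*]$. Hence $N\ge d_1-o(1)$ on $[s_*,s_+]$. This gives
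\[\mathcal L(s_+)\ge\big(\tfrac\alpha4-o(1)\big)|\log s_*|-o(1)>0,\]
a contradiction.

It follows that $N(s)+\int_0^se^2\,ds'/s'$ is nondecreasing, so $\nu=\lim_{s\to0}N(s)$ exists. By \eqref{eq:mono}, $H(4s)\le CH(s)$ and $\log H(s)/\log s\to\nu$. Since $|v|\le C|X|^{1+\alpha}$, we have $\nu\ge1+\alpha$.

Integration by parts gives $\int|x|^2|V|^2G\,dx\le Cs(H+I)\le CsH$. So half of the integral defining $H$ comes from a ball of radius $C\sqrt s$. Averaging in $s$ and using the doubling of $H$, we get $H(r^2)\le C\|v\|_r^2$. The reverse inequality follows from \eqref{eq:forward} and the claim. Thus $\|v\|_r^2$ is comparable to $H(r^2)$, which proves the first assertion. Finally, integrating the first inequality of \eqref{eq:mono} against $ds/s$ over $[r^2/R,R^2r^2]$ proves \eqref{eq:homog}.
\end{proof}

We now work in a fixed compact subset of $\Omega$. Given $M>0$, let $\K_M$ be the set of its points $X\in\K$ at which $\nu(X)$ and the upper limit in Lemma~\ref{lem:mono} are both less than $M$. For an integer $j\ge2$, call $E\subset\K_M$ \emph{$j$-uniform at scale} $\rho\le1/j$ if the following hold:
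\begin{itemize}
\item $\nu$ varies by at most $1/j$ on $E$;
\item for all $X_0\in E$ and $r\le\rho$, we have $\|v\|_{X_0,2r}\le M\|v\|_{X_0,r}$;
\item for the same $X_0$ and $r$, the left side of \eqref{eq:homog} with $R=j$ is at most $\|v\|_{X_0,r}^2/j$.
\end{itemize}
For every $j$, the set $\K_M$ is a countable union of $j$-uniform sets.

\begin{lemma}\label{lem:plane}
For all $M,\theta>0$ there is $j$ with the following property. Let $E$ be $j$-uniform at scale $\rho$, with parabolic diameter at most $r\le\rho/j$. Then the parabolic dilation of $E$ by the factor $1/r$ lies within Euclidean distance $\theta^2$ of an $(n-1)$-dimensional affine subspace of $\R^{n+1}$.
\end{lemma}
\begin{proof}
Suppose this fails for every $j$, with sets $E_j$ and radii $r_j\to0$. Choose points $X_j^0,\dots,X_j^n\in E_j$ one at a time, each at Euclidean distance more than $\theta^2$, after dilation, from the affine span of the previous ones. Relabel them so that $X_j^0$ is the latest in time. Translate $X_j^0$ to the origin and dilate by $1/r_j$. Let $v_j$ be the resulting rescaling of $v$, multiplied by a constant so that $\|v_j\|_{0,1}=1$.

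Along a subsequence, the points converge to affinely independent points $X^0=0$ and $X^i=(x_i,t_i)$ with $-1\le t_i\le0$. Also $\nu(X_j^i)\to\nu\ge1+\alpha$ and $a(Dw(X_j^0))\to A$.

By the doubling condition and Lemma~\ref{lem:local}, the $v_j$ are bounded in $W^{1,2}(Q_R(0))$ for every $R$, and $\partial_tv_j-A:D^2v_j\to0$ in $L^2(Q_R(0))$. After passing to a further subsequence, $|v_j|^2\to\Psi$ in $L^1(Q_R(0))$ for every $R$, with $\Psi\not\equiv0$. Moreover
\begin{equation}\label{eq:limit}
A:D^2\Psi-\partial_t\Psi=\lim_{j\to\infty}2\,ADv_j\cdot Dv_j
\end{equation}
in the sense of distributions.

Since $Q_{r_j}(X_j^i)\subset Q_{4r_j}(X_j^0)$, uniformity gives $Z_{X^i}v_j-\nu v_j\to0$ in $L^2_{\rm loc}(\{t<t_i\})$ for each $i$. In particular $Z_0\Psi=2\nu\Psi$ on $\{t<0\}$. By this homogeneity, $\Psi$ does not vanish identically on $\{t<-1\}$.

On that half-space, subtracting the relations for $X^0$ and $X^i$ gives
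\[(x_i\cdot D+2t_i\partial_t)v_j\to0\quad\text{in }L^2_{\rm loc},\qquad i=1,\dots,n.\]
These $n$ constant vector fields are independent, so they span the kernel of a nonzero linear form $l=\xi\cdot x+ct$. Hence $\Psi=g(l)$ on $\{t<-1\}$. We show that $g=0$, which is a contradiction.

If $\xi\ne0$ and $c\ne0$, homogeneity gives $(l+ct)g'(l)=2\nu g(l)$. Here $l$ and $t<-1$ vary independently, so $g'=0$ and then $g=0$.

If $\xi=0$, then $Dv_j\to0$. By \eqref{eq:limit}, $\Psi$ is constant, and homogeneity forces $\Psi=0$.

If $c=0$, we may assume $A\xi\cdot\xi=1$. Homogeneity gives $g=c_\pm|l|^{2\nu}$ for $\pm l>0$. On $\{l\ne0\}$ we also have $Dv_j-\nu\,v_j\otimes\xi/l\to0$ in $L^2_{\rm loc}$. So \eqref{eq:limit} becomes $g''=2\nu^2g/l^2$, that is, $c_\pm\nu(\nu-1)=0$. Since $\nu>1$, we get $g=0$.
\end{proof}

\begin{theorem}\label{thm:dim}
Let $u$ be a $q$-valued solution of \textup{(\ref{eq:weak})} of class $C^{1,\alpha}$, with $n,k,q\ge1$ arbitrary. Then $\dim_P\Br\le n$. For every $t$, the slice $\Br_t$ is relatively closed and has Hausdorff dimension at most $n-1$. For almost every $t$, it has dimension at most $n-2$, and it is empty if $n=1$.
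\end{theorem}
\begin{proof}
We first bound the dimension of $\K$. An $(n-1)$-dimensional affine subspace of $\R^{n+1}$ is a point if $n=1$, and contains $n-2$ independent spatial directions if $n\ge2$. Consider the part of its Euclidean $\theta^2$-neighborhood that lies in a unit cylinder. This part can be covered by $C\theta^{-n}$ sets of parabolic diameter $\theta$, with $C=C(n)$. Its intersection with a single time slice can be covered by $C\theta^{-(n-1)}$ such sets.

Take $j$ from Lemma~\ref{lem:plane} and apply this covering repeatedly to a $j$-uniform set. Subsets of a $j$-uniform set are again $j$-uniform. We find that its parabolic dimension is at most $n+\log C/\log(1/\theta)$, and that each of its slices has dimension at most $n-1+\log C/\log(1/\theta)$. Now take countable unions, let $\theta\to0$, and then exhaust $\K$ by the sets $\K_M$. This gives $\dim_P\K\le n$ and $\dim\K_t\le n-1$ for every $t$.

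We pass from $\K$ to $\Br$ by induction on $q$. For $q=1$ the branch set is empty. By Theorem~\ref{thm:UC}, every point of $K$ of infinite order is unbranched, so $\Br\cap K\subset\K$. Near a point outside $K$, Lemma~\ref{lem:cluster} splits $u$ into solutions with fewer than $q$ sheets. In a small neighborhood no two of these have a common jet, so $\Br$ is contained there in the union of their branch sets. Countably many such neighborhoods cover $\Omega\setminus K$. This proves the first two dimension bounds. The slices are relatively closed by definition.

Finally let $n\ge2$ and $\eps>0$. For any $\delta>0$, cover $\Br$ by cylinders of radii $r_i<\delta$ with $\sum r_i^{n+\eps}<\delta$. The sum of $r_i^{n-2+\eps}$ over the cylinders that meet time $t$ has integral in $t$ less than $\delta$. By Fatou's lemma, $\mathcal H^{n-2+\eps}(\Br_t)=0$ for almost every $t$, and we let $\eps\to0$ along a sequence. If $n=1$, the bound $\dim_P\Br<2$ shows that the projection of $\Br$ to the time axis has measure zero.
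\end{proof}

\end{document}
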